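# The number of limit cycles of a random polynomial vector field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N_d$ be the number of limit cycles of a planar vector field whose components are independent Kostlan polynomials of degree $d$. Lundberg proved $\mathbb E N_d\ge c_0d$. We prove the matching upper bound, and show that $N_d/d$ converges in $L^1$ to a positive constant. We also determine the limiting distribution of the cycles by position and nesting type. For the real Fubini–Study ensemble the same results hold with $d^2$ in place of $d$. The main tool is a deterministic inequality for the limit cycles of the rotated fields $e^{i\theta}F$, averaged over $\theta$.

## 1. Introduction

### 1.1 Previous results

Let $p,q$ be independent copies of the Kostlan polynomial
$$p(x)=\sum_{j+l\le d}a_{jl}\sqrt{\frac{d!}{j!\,l!\,(d-j-l)!}}\;x_1^jx_2^l,\qquad a_{jl}\ \text{i.i.d. } N(0,1).$$
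Let $N_d$ be the number of limit cycles of $\dot x=(p(x),q(x))$ in the whole plane.

Lundberg [L1] proved $\mathbb EN_d\ge c_0d$. For the number $\hat N_d$ of *empty* cycles, those surrounding no other cycle, he obtained $c_0d\le\mathbb E\hat N_d\le d$, the upper bound coming from a count of equilibria. He suggested that $\mathbb E\hat N_d/d$ converges, and proved the analogous statement for empty cycles of the Bargmann–Fock field. He left open any upper bound or asymptotic for the total number of cycles. He also asked whether the mean grows faster than $d^2$ in the real Fubini–Study ensemble [L1, §6.1].

Upper bounds and asymptotics for the mean are known for small random perturbations of a linear center [B1, B2, L1, KLN]. To my knowledge, no polynomial upper bound for $\mathbb EN_d$ was known. The preprint [O] announces that the maximal number $H(d)$ of limit cycles in degree $d$ is finite. However, $H(d)\ge\lfloor d/12\rfloor^4$ for $d\geq24$ by [L2], so no worst-case bound can give the results below. We use neither [O] nor the Écalle–Ilyashenko finiteness theorem.

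### 1.2 New results

An *invariant ensemble* is the law of $p(x)=P(x_1,x_2,1)$, where $P$ is a centered Gaussian homogeneous polynomial of degree $d\geq1$ on $\mathbb R^3$, with $O(3)$-invariant law and variance one on $S^2$. Its covariance on $S^2$ is $K(\xi\cdot\xi')$, where $K=\sum_{l\le d}w_l\mathcal L_l$ is a convex combination of Legendre polynomials. Put
$$\lambda=\Big(\sum_l w_l\,(1+l(l+1))^4\Big)^{1/8}\in[1,d+1].$$

For the Kostlan ensemble $K(t)=t^d$. Here $\lambda^8$ is the value of $(1-\Delta_{S^2})^4\xi_3^d$ at the north pole. The derivatives of order $j$ of $(1-\xi_1^2-\xi_2^2)^{d/2}$ at $0$ are $O(d^{j/2})$, so $\lambda\le C\sqrt d$. The *real Fubini–Study ensemble* has $w_l$ proportional to $2l+1$ for $l\le d$, $l\equiv d \pmod 2$.

Throughout, $p,q$ are independent samples from one ensemble, and $N_d$ counts all limit cycles of $(p,q)$.

**Theorem A.** *In every invariant ensemble, almost surely all closed orbits are hyperbolic, and $\mathbb EN_d\le C\lambda^2$ with an absolute constant $C$. In particular, $\mathbb EN_d=O(d)$ for the Kostlan ensemble, and $\mathbb EN_d=O(d^2)$ uniformly over all invariant ensembles.*

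For the limit theorem set
$$k=\sqrt d,\quad \kappa(t)=e^{-t^2/2}\quad\text{(Kostlan)};\qquad k=d,\quad \kappa(t)=2J_1(t)/t\quad\text{(real Fubini–Study)}.$$
Let $f_1,f_2$ be independent centered Gaussian functions on $\mathbb R^2$ with covariance $\kappa(|u-u'|)$.

The *type* of a hyperbolic cycle $\gamma$ is the set consisting of $\gamma$ and the hyperbolic cycles inside it, ordered by nesting and taken up to isomorphism. When finite, it is a rooted tree. Write $\operatorname{ctr}\gamma$ for the centroid of the interior of $\gamma$.

For a set $\mathcal T$ of finite rooted trees and $0<a\le1$, let $\nu_{\mathcal T}(a)$ be the expected number of hyperbolic cycles of $(af_1,f_2)$ with type in $\mathcal T$ and centroid in $[0,1]^2$. Write $\nu(a)$ when $\mathcal T$ contains all finite rooted trees. Put $\langle x\rangle=(1+|x|^2)^{1/2}$.

**Theorem B.** *Consider either of these two ensembles, and let $\mathcal T\neq\emptyset$. Then $0<\nu_{\mathcal T}(a)<\infty$ for all $a$. For every bounded continuous $\zeta:\mathbb R^2\to\mathbb R$, as $d\to\infty$,*
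$$\frac1{k^2}\sum_{\gamma:\ \operatorname{type}\gamma\in\mathcal T}\zeta(\operatorname{ctr}\gamma)\ \longrightarrow\ \int_{\mathbb R^2}\zeta(x)\,\frac{\nu_{\mathcal T}(1/\langle x\rangle)}{\langle x\rangle^{3}}\,dx\qquad\text{in }L^1,$$
*where the sum is over limit cycles of $(p,q)$. In particular,*
$$\frac{N_d}{k^2}\ \longrightarrow\ c=2\pi\int_0^1\nu(a)\,da\in(0,\infty)\qquad\text{in }L^1 .$$

Thus $\mathbb EN_d\sim cd$ for the Kostlan ensemble and $\mathbb EN_d\sim c'd^2$ for the real Fubini–Study ensemble. The one-vertex tree gives the asymptotic for $\mathbb E\hat N_d$ suggested in [L1]. In §5.1 we also extend the Bargmann–Fock theorem of [L1] from empty cycles to all cycles. We do not evaluate the constants numerically.

The method gives a deterministic result as well. Identify $\mathbb R^2$ with $\mathbb C$.

**Theorem C.** *Let $F=p+iq$ be any polynomial vector field of degree at most $d$, and let $\Gamma_\theta$ be the union of the limit cycles of $e^{i\theta}F$. For every disc $B$ of radius $R$,*
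$$\frac1\pi\int_0^\pi\operatorname{length}(\Gamma_\theta\cap B)\,d\theta\le(\pi d+2)R .$$
*The coefficient $\pi$ of $d$ cannot be lowered.*

### 1.3 Method and credit

The law of $p+iq$ is invariant under multiplication by $e^{i\theta}$, so we may average over $\theta$ first. Such rotated families were introduced by Duff [D], who showed that their closed orbits are disjoint and sweep out annuli. The angle $\Theta(x)$ for which a closed orbit passes through $x$ is a version of the "limit cycles function" of [CGS]. The new step is to bound $\nabla\Theta$ on average by means of a Riccati equation, with weights that play the role of Dulac functions, and then apply the coarea formula.

Theorem B follows the local-to-global strategy of Nazarov and Sodin [NS] for nodal sets. Nesting statistics in that setting are due to Sarnak and Wigman [SW].

**Notation.** $B(x,R)$ is a closed disc, $B_R=B(0,R)$, and $\|\cdot\|_s$ is the $L^s$ norm of a random variable. Constants $C$ may change from line to line. In §§2–3 they are absolute.

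## 2. Averaging over rotations

We use three classical facts about a closed orbit of a $C^1$ planar field (see [P, Ch. 3]).

- **(F1)** It surrounds a zero of the field.
- **(F2)** It meets a transversal segment at most once.
- **(F3)** It does not meet a smooth Jordan curve to which the field is everywhere transverse.

Let $F:\mathbb R^2\to\mathbb C$ be smooth, with zero set $Z$, and put $F_\theta=e^{i\theta}F$. Off $Z$ let $\phi=\arg F$, defined locally. Then $|\nabla\phi|\le\|DF\|/|F|$. Let $\mathcal H(F)$ be the set of hyperbolic closed orbits of $F$.

A *leaf* is a closed orbit of some $F_\theta$. If $\theta\not\equiv\theta'\pmod\pi$, then $F_{\theta'}$ is transverse to every closed orbit of $F_\theta$. By (F3), distinct leaves are disjoint. Let $\Omega=\Omega(F)$ be their union. For $x\in\Omega$, let $\gamma_x$ be the leaf through $x$, let $L(x)$ be its length, and let $\Theta(x)\in\mathbb R/\pi\mathbb Z$ be its angle.

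On a closed orbit of $F_\theta$ put
$$T=F_\theta/|F|,\qquad \mathbf n=iT,\qquad b=\partial_{\mathbf n}\phi=\operatorname{div}(F_\theta/|F|).$$
A prime denotes the arclength derivative in the direction $T$.

**Lemma 2.1.**

(a) *$\Omega$ is open, $\Theta$ is smooth, and $\gamma_x$ depends continuously on $x$ in the $C^1$ topology.*

(b) *$\nabla\Theta(x)\ne0$ if and only if $\gamma_x$ is hyperbolic. For almost every $\theta$, all closed orbits of $F_\theta$ are hyperbolic.*

(c) *Along a leaf, $\nabla\Theta=v\,\mathbf n$ with $v'=-v(b+v)$.*

(d) *Let smooth fields $F_n$ converge to $F$ in $C^2_{\rm loc}$, and let $S\subset\Omega(F)$ be compact. Then $S\subset\Omega(F_n)$ for large $n$. Uniformly on $S$, $\nabla\Theta_n\to\nabla\Theta$ and $\gamma_{n,x}\to\gamma_x$ in $C^1$.*

*Proof.* Let $\Phi_\theta^\tau$ be the flow of $F_\theta$. Consider the equation
$$\Phi_\theta^\tau(x)-x=0\tag{2.1}$$
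near a solution in which $x\in\Omega$ and $\tau$ is the minimal period. Linearizing $x'=e^{i(\phi(x)+\theta)}$ shows that the normal component $\xi$ of a variation of the orbit satisfies $\xi'=b\xi+\delta\theta$. A change of time affects only the tangential component. Hence the multiplier of the orbit is $\exp\oint b\,ds$, and the $\theta$-derivative of the left side of (2.1) has normal component
$$I_0=\int_0^L\exp\Big(\int_s^Lb\Big)\,ds>0 .$$
The $\tau$-derivative is the nonzero tangent vector $F_\theta(x)$. The implicit function theorem therefore solves (2.1) for $(\theta,\tau)$, with $x$ and the field as parameters. This gives (a) and (d).

Since $\Theta$ is constant on leaves, $\nabla\Theta=v\mathbf n$. Differentiating (2.1) in the direction $\mathbf n$ gives $vI_0=1-\exp\oint b\,ds$. This and Sard's theorem give (b).

Finally, let $V=e^{i(\phi+\Theta)}$, defined locally. The field $vV=-i\nabla\Theta$ is divergence free, and $\operatorname{div}V=\partial_{\mathbf n}(\phi+\Theta)=b+v$. This gives (c). ∎

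By (b) and the coarea formula, every Borel function $g\ge0$ on $\Omega$ satisfies
$$\int_0^\pi\sum_{\gamma\in\mathcal H(F_\theta)}\oint_\gamma g\,ds\,d\theta=\int_\Omega g\,|\nabla\Theta|\,dx.\tag{2.2}$$
The next inequality removes the unknown factor $|\nabla\Theta|$.

**Proposition 2.2.** *If $g\ge0$ is Borel on $\Omega$ and $C^1$ along each leaf, then*
$$\int_0^\pi\sum_{\gamma\in\mathcal H(F_\theta)}\oint_\gamma g\,ds\,d\theta\le\int_\Omega|g'+bg|\,dx.\tag{2.3}$$

*Proof.* On a hyperbolic leaf $u=1/v$ is periodic, and $u'=bu+1$ by Lemma 2.1(c). Thus $(gu)'=(g'+bg)u+g$. Integrating around the leaf gives
$$\oint g\,ds\le\oint\frac{|g'+bg|}{|\nabla\Theta|}\,ds .$$
Apply (2.2) to the integrand on the right, extended by zero where $\nabla\Theta=0$. ∎

In particular, for smooth $g\geq0$ on the plane,
$$\int_0^\pi\sum_{\gamma\in\mathcal H(F_\theta)}\oint_\gamma g\,ds\,d\theta\le\int_{\mathbb R^2\setminus Z}\big(g|\nabla\phi|+|\nabla g|\big)\,dx.\tag{2.4}$$

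**Proof of Theorem C.** Assume $F\not\equiv0$. The set $\{\phi\equiv\alpha \bmod\pi\}$ lies in $\{p\sin\alpha=q\cos\alpha\}$. For all but at most one $\alpha\in[0,\pi)$, this is an algebraic curve of degree at most $d$. By Crofton's formula its length in a disc of radius $R$ is at most $\pi dR$. The coarea formula then bounds the integral of $|\nabla\phi|$ over that disc by $\pi^2dR$.

In (2.4), let $g$ decrease to the indicator of $B$ with $\int|\nabla g|\to2\pi R$. Together with Lemma 2.1(b), this proves the bound.

For sharpness let $d=2m+1$ and $F(z)=iz(1+iAh(|z|^2))$, where the real polynomial $h$ has degree $m$ and $m$ simple roots just below $R^2$. The circles on which $h(|z|^2)=-(\tan\theta)/A$ are limit cycles of $F_\theta$. Letting $A\to\infty$, and then moving the roots towards $R^2$, makes their average length in $B_R$ tend to $\pi(d-1)R$. ∎

For a Borel family $\mathcal C$ of Jordan curves, let $\Omega_{\mathcal C}$ be the union of the leaves belonging to $\mathcal C$, and put
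$$m_F(\mathcal C)=\frac1\pi\int_0^\pi\#\big(\mathcal H(F_\theta)\cap\mathcal C\big)\,d\theta .$$
The choice $g=1/L$ in (2.3) bounds $m_F$, but the resulting integral can diverge logarithmically at a zero of $F$. The next lemma repairs this.

Let $\sigma(x)$ be the least singular value of $DF(x)$. Put $t(x)=\operatorname{diam}\gamma_x$ and $\delta(x)=\operatorname{dist}(x,Z)$. Then $L\ge2t$, and $t\ge\delta$ by (F1).

**Lemma 2.3.** *Let $\rho\ge0$ be continuous, and suppose that $\rho(x)\sup_{B(x,\rho(x))}\|D^2F\|\le\sigma(x)$ for $x\in\Omega_{\mathcal C}$. Then*
$$m_F(\mathcal C)\le C\int_{\Omega_{\mathcal C}}\frac{\|DF\|}{|F|\,\max(t,\rho)}\,dx .$$

*Proof.* On each leaf $\gamma\in\mathcal C$ we choose $g$ with $\oint g\,ds=1$, and we set $g=0$ on all other leaves. By (2.3) it suffices to bound $|g'+bg|$ by a constant times the stated integrand. Let $\rho_*=\max_\gamma\rho=\rho(y)$, with $y\in\gamma$.

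If $\rho_*<10t$, take $g=1/L$. Then $|g'+bg|\le\|DF\|/(2t|F|)$, which suffices.

Suppose $\rho_*\ge10t$, and put $\sigma_*=\sigma(y)$. The disc $B(y,t)$ contains $\gamma$ and its interior. On this disc,
$$\|D^2F\|\le\sigma_*/\rho_*,\qquad\|DF-DF(y)\|\le\sigma_*/10 .$$
Here $\sigma_*>0$, since an affine field with singular linear part has no closed orbit. Let $z$ be a zero inside $\gamma$. For $x\in\gamma$ the second inequality gives
$$0.9\,\sigma_*|x-z|\le|F(x)|\le2t\,\|DF(x)\|.\tag{2.5}$$
Some point of $\gamma$ is at distance at least $t/2$ from $z$. Hence $|x-z|\ge t/4$ on an arc of length $t/2$, and
$$I:=\oint_\gamma|F|\,ds\ge\sigma_*t^2/9.$$

Let $\theta$ be the angle of $\gamma$. By the divergence theorem, $\operatorname{div}F_\theta$ vanishes somewhere inside $\gamma$. Therefore $|\operatorname{div}F_\theta|\le2t\sigma_*/\rho_*$ on $\gamma$. Take $g=|F|/I$. Using (2.5),
$$|g'+bg|=\frac{|\operatorname{div}F_\theta|}{I}\le\frac{18}{t\rho_*}\le\frac{36\,\|DF\|}{|F|\,\rho_*}.$$
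This suffices because $\rho_*\ge\max(t,\rho)$ on $\gamma$. The function $g$ is Borel by Lemma 2.1(a). ∎

Near infinity we use a comparison argument instead.

**Lemma 2.4.** *Suppose $F\ne0$ and $|x\cdot\nabla\phi|\le\varepsilon$ on $\{|x|\ge R\}$. Then $\mathcal C=\{\gamma:R\le\min_\gamma|x|<2R\}$ satisfies $m_F(\mathcal C)\le\varepsilon$.*

*Proof.* By (F1), every leaf in $\mathcal C$ surrounds the origin. Two disjoint Jordan curves surrounding the origin have different values of $s(\gamma)=\log\min_\gamma|x|$. So $s$ is injective on these leaves.

Take two of them, with angles $\theta_1,\theta_2$ and values $s_1<s_2$, and put $h=e^{s_2-s_1}$. The curves $h\gamma_1$ and $\gamma_2$ have the same value of $s$, so they meet. At the point $hy$, with $y\in\gamma_1$, the angle between $F_{\theta_2}$ and the tangent of $h\gamma_1$ is
$$\theta_2-\theta_1+\phi(hy)-\phi(y),\qquad\text{where }\ |\phi(hy)-\phi(y)|\le\varepsilon(s_2-s_1).$$
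By (F3) this angle belongs to $\pi\mathbb Z$ for some $y$. Thus $\Theta$ is an $\varepsilon$-Lipschitz function of $s$ on a subset of an interval of length $\log2$. By the area formula, the integral over $\theta$ of its number of preimages is at most $\varepsilon\log2$. ∎

## 3. Proof of Theorem A

Let $\Pi(x)=(x_1,x_2,1)/\langle x\rangle\in S^2$ and
$$F=(P+iQ)\circ\Pi=\langle x\rangle^{-d}(p+iq).$$
This field has the same orbits and return maps as $(p,q)$.

Hyperbolic cycles have locally unique continuations under $C^1$ perturbation. So the pairs $(F,\gamma)$ with $\gamma\in\mathcal H(F)$ are covered by countably many graphs of continuous maps, and all counts used below are measurable. The fields with a non-hyperbolic closed orbit form an $F_\sigma$ set.

Each $F_\theta$ has the law of $F$. By Fubini's theorem and Lemma 2.1(b), almost surely all closed orbits of $F$ are hyperbolic, and
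$$\mathbb E\,\#\big(\mathcal H(F)\cap\mathcal C\big)=\mathbb E\,m_F(\mathcal C).\tag{3.1}$$

### 3.1 Gaussian estimates

Write $r=\langle x\rangle$. The singular values of $D\Pi(x)$ are $r^{-2}$, in the radial direction, and $r^{-1}$. Also $\|D^j\Pi\|\le Cr^{-j}$ for $j\le4$.

By Jensen's inequality, $\mathbb E\|P\|_{H^j(S^2)}^2\le C\lambda^{2j}$ for $j\le4$. By invariance, the covariant derivatives satisfy the same bounds at each point. Hence
$$\mathbb E\|D^jF(x)\|^2\le C(\lambda/r)^{2j},\qquad 0\le j\le4.\tag{3.2}$$

Let $\mu^2\le\lambda^2$ be the variance of a unit tangential derivative of $P$ on $S^2$. If $\mu=0$ then $F$ is constant, so assume $\mu>0$. The vector $F(x)$ is standard Gaussian, and
$$DF(x)=\mu\,W\,D\Pi(x),$$
where $W$ is a standard Gaussian $2\times2$ matrix in an orthonormal tangent frame. Since the variance of $P$ is constant on $S^2$, $W$ is independent of $F(x)$.

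We have $|F(x)|^{-1}\in L^s$ for $s<2$. Consequently,
$$\big\|\,|\nabla\phi(x)|\,\big\|_{3/2}\le C\lambda/r.\tag{3.3}$$
The least singular value $\sigma_W=|\det W|/\|W\|$ satisfies $\sigma_W^{-1}\in L^s$ for $s<1$, because $|\det W|$ is distributed as a product of independent chi variables with one and two degrees of freedom. Also $\sigma(x)\ge\mu r^{-2}\sigma_W$.

Put
$$\ell=\frac r{2\lambda},\qquad M(x)=1+\|F(x+\ell\,\cdot)\|_{C^2(B_1)},\qquad\rho(x)=\frac{\ell^2\sigma(x)}{M(x)} .$$
Then $\rho\le\ell$, and $\rho$ satisfies the hypothesis of Lemma 2.3. On $B(x,r/2)$ we have $r/2\le\langle y\rangle\le3r/2$. So (3.2), the embedding $H^4(B_1)\subset C^2(B_1)$, and the equivalence of moments of Gaussian norms give $\|M(x)\|_s\le C_s$ for all $s<\infty$.

By the Kac–Rice formula [AW, Thm. 6.2], the zeros of $F$ have mean density $\mu^2/(2\pi r^3)$. Set $Y(x)=\delta(x)^{-1}\mathbf 1_{\{\delta(x)\le r/2\}}$. Markov's inequality for the number of zeros in $B(x,\min(1/y,r/2))$ gives $\mathbb P(Y>y)\le C\mu^2r^{-3}y^{-2}$ for all $y>0$. Therefore
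$$\|Y(x)\|_s\le C_s\,\mu\, r^{-3/2}\qquad(s<2).$$

### 3.2 Local cycles

Call a curve *local* if $\operatorname{diam}\gamma\le\frac12\min_\gamma\langle x\rangle$, and *global* otherwise. On a local leaf $\delta\le t\le r/2$, so $1/t\le Y$. For any family $\mathcal C$ of local curves, Lemma 2.3 gives
$$m_F(\mathcal C)\le C\int_{\Omega_{\mathcal C}}J\,dx,\qquad J=\frac{\|DF\|}{|F|}\,Y^{3/4}\rho^{-1/4}.\tag{3.4}$$
From $\|DF\|\le M/\ell$ and $\rho^{-1}\le4M\lambda^2/(\mu\sigma_W)$ we obtain
$$J\le C\,\frac\lambda r\Big(\frac{\lambda^2}\mu\Big)^{1/4}\cdot M^{5/4}\cdot\big(|F|^{-1}\sigma_W^{-1/4}\big)\cdot Y^{3/4}.$$
The three random factors lie in $L^s$ for $s<\infty$, for $s<2$ (by independence), and for $s<8/3$, respectively. Since $\frac12+\frac38<\frac89$, Hölder's inequality yields
$$\|J(x)\|_{9/8}\le C\lambda^{3/2}\mu^{1/2}r^{-17/8}\le C\lambda^2\langle x\rangle^{-17/8}.\tag{3.5}$$
This is integrable over the plane. So the expected number of local cycles is at most $C\lambda^2$.

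### 3.3 Global cycles

Let $R=2^j$. For $j\ge1$, let $\mathcal G_j$ consist of the global curves with $R\le\min_\gamma|x|<2R$. Let $\mathcal G_0$ consist of those with $\min_\gamma|x|<2$.

A curve in $\mathcal G_j$ has length greater than $R$, so it has length at least $R$ inside $B_{3R}$. Apply (2.4) with $g=R^{-1}g_0(x/R)$, where $g_0\geq0$ is a fixed bump function equal to $1$ on $B_3$ and supported in $B_4$. By (3.3) and Minkowski's inequality,
$$\|m_F(\mathcal G_j)\|_{3/2}\le C\lambda.\tag{3.6}$$

For large $j$ we need decay. Let $H$ be the maximum norm of the differential of $P+iQ$ on $S^2$. By Sobolev embedding, $\mathbb EH\le C\lambda^3$. Consider the event
$$E_R=\big\{H\le R^{1/4},\ \ |F(x)|\ge R^{-1/2}\text{ for all }|x|\ge R\big\}.$$
On $E_R$ we have $|x\cdot\nabla\phi|\le H|x|r^{-2}/|F|\le R^{-1/4}$ for $|x|\ge R$. For $j\geq1$, Lemma 2.4 then gives $m_F(\mathcal G_j)\le R^{-1/4}$.

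To estimate $\mathbb P(E_R^c)$, take $\lceil R^{3/4}\rceil$ equally spaced points on the equator. If $|x|\ge R$, then $\Pi(x)$ is within $5R^{-3/4}$ of one of them. If $H\le R^{1/4}$ and $E_R$ fails, then $|P+iQ|\le6R^{-1/2}$ at one of these points. At each point this has probability at most $18/R$. Together with Markov's inequality for $H$, this gives $\mathbb P(E_R^c)\le C\lambda^3R^{-1/4}$.

By (3.6) and Hölder's inequality,
$$\mathbb E\,m_F(\mathcal G_j)\le C\min\big(\lambda,\ \lambda^22^{-j/12}\big).$$
Summing over $j$ gives
$$\mathbb E\,\#\{\text{global limit cycles}\}\le C\lambda\log(2\lambda).\tag{3.7}$$
Together with §3.2, this proves Theorem A. ∎

### 3.4 A tail estimate

In the two ensembles of Theorem B we have $\lambda\le Ck$. For $A\ge2$,
$$\limsup_{d\to\infty}\,k^{-2}\,\mathbb E\,\#\big\{\gamma\in\mathcal H(F):\ \gamma\not\subset B_A\ \text{ or }\ \operatorname{diam}\gamma>A^2/k\big\}\le CA^{-1/8}.\tag{3.8}$$
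Indeed, global cycles are negligible by (3.7). A local cycle not contained in $B_A$ lies in $\{\langle x\rangle\ge A/2\}$, so by (3.4) and (3.5) these contribute at most $C\lambda^2A^{-1/8}$. For cycles in $B_A$ of diameter greater than $A^2/k$, use (2.3) with $g=k/A^2$ on those leaves and $g=0$ on the others. By (3.3) they contribute at most $Ck\lambda/A$.

## 4. Continuity of the averaged count

To pass to a scaling limit we must show that no cycles are lost in the limit, even in expectation. Averaging over $\theta$ makes this a deterministic statement.

A *weight* is a bounded function $\chi\ge0$ on $C^1$ Jordan curves that is continuous in the $C^1$ topology and vanishes on curves not contained in some fixed disc. Put
$$N_\chi(F)=\sum_{\gamma\in\mathcal H(F)}\chi(\gamma).$$
Let $N_{\chi,\mathcal T}(F)$ be the same sum restricted to cycles with type in $\mathcal T$.

**Proposition 4.1.** *Let smooth fields $F_n$ converge in $C^2_{\rm loc}$ to a smooth field $G$ whose zeros are all nondegenerate. Then $\int_0^\pi N_\chi(G_\theta)\,d\theta<\infty$ for every weight $\chi$, and*
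$$\int_0^\pi\big|N_{\chi,\mathcal T}(e^{i\theta}F_n)-N_{\chi,\mathcal T}(G_\theta)\big|\,d\theta\to0 .$$

*Proof.* Let $B$ be a disc containing all curves of positive weight. Let $\Omega_n$ be the union of the leaves of $F_n$ contained in $B$. Constants in this proof may depend on $G$, $B$ and $\chi$.

**Step 1: leaves filling a small area contribute little.** Apply Lemma 2.3 to $F_n$ with $\rho_n=\min(1,\sigma_n/M_0)$, where $M_0>0$ bounds all $\|D^2F_n\|$ on the $1$-neighborhood of $B$.

For large $n$, the function $\max(\delta_n,\rho_n)$ is bounded below on $B$ by a positive constant, since otherwise $G$ would have a degenerate zero. Also $\int_B|F_n|^{-3/2}\le C$ for large $n$, because near each zero of $G$ the map $F_n$ is injective with Jacobian bounded away from zero. So for every family $\mathcal C$ of leaves of $F_n$ in $B$,
$$m_{F_n}(\mathcal C)\le C\int_{\Omega_{\mathcal C}}|F_n|^{-1}\,dx\le C\,|\Omega_{\mathcal C}|^{1/3},\tag{4.1}$$
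where $|\Omega_{\mathcal C}|$ denotes area. The same bound for $G$ proves the finiteness assertion.

**Step 2: the fields $G_\theta$ have only countably many saddle connections in total.** This is the classical Melnikov computation for rotated fields, and it includes homoclinic loops.

The saddles of $G_\theta$ are the countably many zeros with $\det DG<0$. They do not depend on $\theta$. By the stable manifold theorem with parameters, locally in $\theta$ the unstable and stable separatrices are given by solutions $U^-(\theta,\tau)$ and $U^+(\theta,\tau)$. These are smooth in $\theta$, and $\partial_\theta U^\pm$ is bounded as $\tau\to\pm\infty$.

The determinant $w^\pm=\det\big(G_\theta(U^\pm),\partial_\theta U^\pm\big)$ satisfies $\dot w=(\operatorname{div}G_\theta)\,w+|G|^2$. Therefore
$$w^\pm(\tau)\exp\Big(-\int_0^\tau\operatorname{div}G_\theta\Big)$$
is strictly increasing. It tends to $0$ as $\tau\to\pm\infty$. For example, if the saddle has eigenvalues $\alpha_s<0<\alpha_u$, then for $U^+$ it is $O\big(e^{(\alpha_s-(\alpha_s+\alpha_u)+o(1))\tau}\big)$. Hence $w^->0>w^+$.

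It follows that every zero of $(\theta,\tau)\mapsto U^-(\theta,\tau)-U^+(\theta,0)$ has nonzero Jacobian and is isolated. Countably many such maps account for all connections, which proves the claim.

**Step 3: $|\Omega_n\setminus\Omega(G)|\to0$.** Suppose that $G(x)\ne0$, that $x\notin\Omega(G)$, and that $x\in\Omega_n$ for infinitely many $n$. By Step 2 and the reverse Fatou lemma, it suffices to show that $x$ lies on a saddle connection of some $G_\theta$.

Along a subsequence, $x$ lies on closed orbits $\gamma_n\subset B$ of $e^{i\theta_n}F_n$, with $\theta_n\to\theta$. The $G_\theta$-orbit $O$ of $x$ stays in $B$ for all time and is not closed. It cannot meet a transversal segment twice: otherwise $\gamma_n$ would meet a slightly longer transversal segment twice, contrary to (F2).

So the forward limit set of $O$ contains no regular point. Being connected, it is a single zero $z$. This zero is not a source. It is not a sink, because then $O$, and hence $\gamma_n$, would cross a small transverse ellipse around $z$, contrary to (F3). Its eigenvalues are not purely imaginary, because then $O$ would spiral and meet a transversal radial segment twice. So $z$ is a saddle. The same argument applies in backward time.

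**Step 4: convergence of $N_\chi$.** Fix $\varepsilon>0$ and a compact $S\subset\Omega(G)$ with $|(B\cap\Omega(G))\setminus S|<\varepsilon$. By Step 3 and (4.1), the leaves of $F_n$ that miss $S$ contribute at most $C\varepsilon^{1/3}+o(1)$ to $\int_0^\pi N_\chi(e^{i\theta}F_n)\,d\theta$.

By Lemma 2.1(a),(d), for large $n$ the leaves that meet $S$ lie in a fixed compact set $S'\subset\Omega(G)$. By (2.2) and Lemma 2.1(d), they contribute at most
$$\int_{S'}\chi(\gamma_{n,x})\frac{|\nabla\Theta_n|}{L_n}\,dx\ \longrightarrow\ \int_{S'}\chi(\gamma_x)\frac{|\nabla\Theta|}{L}\,dx\le\int_0^\pi N_\chi(G_\theta)\,d\theta .$$
Letting $\varepsilon\to0$ gives
$$\limsup_n\int_0^\pi N_\chi(e^{i\theta}F_n)\,d\theta\le\int_0^\pi N_\chi(G_\theta)\,d\theta.$$

On the other hand, hyperbolic cycles persist, so $\liminf_n N_\chi(e^{i\theta}F_n)\ge N_\chi(G_\theta)$ for every $\theta$. The negative part of $N_\chi(e^{i\theta}F_n)-N_\chi(G_\theta)$ thus tends to zero in $L^1(d\theta)$ by dominated convergence. By the last display, so does the positive part.

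**Step 5: types.** Choose a weight $\tilde\chi$ equal to $1$ on all curves in $B$. By Step 4, every subsequence has a further subsequence along which $N_{\tilde\chi}(e^{i\theta}F_n)\to N_{\tilde\chi}(G_\theta)$ for almost every $\theta$.

For almost every $\theta$, Step 1 shows that $G_\theta$ has finitely many hyperbolic cycles in each disc. Take those in a disc supporting $\tilde\chi$. Their continuations already account for the whole limit $N_{\tilde\chi}(G_\theta)$. So for large $n$, every hyperbolic cycle of $e^{i\theta}F_n$ in $B$ is one of these continuations.

Continuation preserves nesting. Hence $N_{\chi,\mathcal T}(e^{i\theta}F_n)\to N_{\chi,\mathcal T}(G_\theta)$ for almost every $\theta$ along the subsequence. These functions are dominated by the $L^1$-convergent sequence $N_\chi(e^{i\theta}F_n)$, so they converge in $L^1$. ∎

## 5. Proof of Theorem B

### 5.1 The local limits

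Let $F_{d,x}(u)=F(x+u/k)$, with $F$ as in §3. In both ensembles,
$$K(\cos(t/k))\to\kappa(t)\quad(t\ge0),\qquad K(\cos t)\to0\quad(0<t<\pi),$$
locally uniformly. For $K(t)=t^d$ this is immediate. For the real Fubini–Study ensemble it follows from three classical formulas:

- $\mathcal L_l(\cos(t/d))=J_0(lt/d)+o(1)$, uniformly for $l\le d$ and bounded $t$;
- $\int_0^12sJ_0(st)\,ds=2J_1(t)/t$;
- $|\mathcal L_l(\cos t)|\le(l\sin t)^{-1/2}$.

By (3.2), the fields $F_{d,x}$ are tight in $C^2_{\rm loc}$. Put $G=f_1+if_2$ and
$$\Lambda_x=\big(D\Pi(x)^{\mathsf T}D\Pi(x)\big)^{1/2},\qquad G^x(u)=G(\Lambda_xu).$$
Convergence of covariances shows that, for $x\ne y$,
$$(F_{d,x},F_{d,y})\to(G^x,\tilde G^y)\quad\text{in law in }C^2_{\rm loc},\tag{5.1}$$
where $\tilde G$ is an independent copy of $G$. The field $G^x$ is smooth and stationary, and its law is invariant under multiplication by $e^{i\theta}$. Its zeros are almost surely nondegenerate, since its values have a bounded density [AW, Prop. 6.5].

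The substitution $w=\Lambda_xu$ turns $\dot u=G^x(u)$ into $\dot w=\Lambda_xG(w)$. The eigenvalues of $\Lambda_x$ are $r^{-2}$ and $r^{-1}$, where $r=\langle x\rangle$. In an orthonormal eigenbasis, the latter field therefore has the law of $r^{-1}(r^{-1}f_1,f_2)$. Since $\det\Lambda_x=r^{-3}$, the centroids of the cycles of $G^x$ with type in $\mathcal T$ have intensity
$$I(x)=r^{-3}\,\nu_{\mathcal T}(1/r).\tag{5.2}$$

This intensity is finite. Indeed, apply the argument for (3.4) and (3.5) to all leaves of $G^x$, now with $\ell=1$ and $Y=1/\delta$. The zeros have constant finite intensity, so $Y\in L^s$ for $s<2$. The other factors have the same integrability as before. Thus $\mathbb EJ$ is a finite constant, and the expected number of cycles contained in $B_R$ is at most $C_xR^2$. A cycle with centroid in $B_R$ and diameter at most $A$ lies in $B_{R+A}$. Letting $R\to\infty$ and then $A\to\infty$ gives $I(x)<\infty$. Every $a\in(0,1]$ equals $1/\langle x\rangle$ for some $x$, so $\nu_{\mathcal T}(a)<\infty$.

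Conversely, a cycle contained in $B_R$ has its centroid in $B_R$. Taking $x=0$, the two inclusions give
$$\mathbb E\,\#\{\text{limit cycles of }(f_1,f_2)\text{ in }B_R\}\sim\pi\nu(1)R^2,$$
with $\nu(1)>0$ by the next subsection. For $\kappa(t)=e^{-t^2/2}$ this is the Bargmann–Fock theorem of [L1] without the restriction to empty cycles.

### 5.2 Positivity

Fix a finite rooted tree, and choose disjoint circles nested according to it. Choose a smooth function $h$ tending to $+\infty$ at infinity, whose zero set is the union of the circles. We may arrange that $0$ is a regular value and that $h$ has finitely many critical points, all nondegenerate. Let $\beta$ be a smooth cutoff equal to $1$ near the circles and to $0$ near the critical points. Put
$$X=-h\nabla h+\beta\, i\nabla h,\qquad\text{so that}\qquad X\cdot\nabla h=-h|\nabla h|^2 .$$
The circles are hyperbolic cycles of $X$. The zeros of $X$ are the critical points of $h$, and they are hyperbolic.

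Fix a disc containing the circles in its interior. We claim that fields close to $X$ in $C^2_{\rm loc}$ have no closed orbits in this disc except the continuations of the circles.

Otherwise there are fields $X_n\to X$ with other closed orbits $\gamma_n$, converging in the Hausdorff metric to a connected $X$-invariant set $\Gamma$. By (F3), $\gamma_n$ eventually misses any given nonzero regular level of $h$. So $h$ is constant on $\Gamma$, and hence $h|\nabla h|^2=0$ there. Thus $\Gamma$ is one of the circles or a critical point. Both possibilities contradict hyperbolicity. Therefore all fields in a neighborhood of $X$ have a cycle of the prescribed type.

The law of $(af_1,f_2)$ has full support in $C^2_{\rm loc}$. Indeed, the support of a Gaussian measure is the closure of its Cameron–Martin space. The spectral measure of $f_j$ has a positive continuous density near $0$, so this space contains the real Fourier transforms of smooth functions supported near $0$. Approximating derivatives of the Dirac mass shows that its closure contains all polynomials, and these are dense.

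So with positive probability $(af_1,f_2)$ has a cycle of the prescribed type. By stationarity, $\nu_{\mathcal T}(a)>0$.

### 5.3 The law of large numbers

First let $\zeta$ have compact support. Fix an integer $A\geq2$ and a continuous $\psi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,A^2]$ and to $0$ beyond $A^2+1$. Fix a continuous compactly supported $\eta\ge0$ on $\mathbb R^2$ with integral one. Then
$$\chi(\gamma)=\eta(\operatorname{ctr}\gamma)\,\psi(\operatorname{diam}\gamma)$$
is a weight. Put
$$X_d(x)=N_{\chi,\mathcal T}(F_{d,x}),\qquad X(x)=N_{\chi,\mathcal T}(G^x),\qquad I_A(x)=\mathbb EX(x).$$
By stationarity and (5.2), $I_A(x)$ increases to $I(x)$ as $A\to\infty$.

The curves counted by $\chi$ correspond to curves in $B(x,C_\chi/k)$, and these are local for large $d$. By (3.4) and (3.5), uniformly in $x$ and large $d$,
$$\Big\|\frac1\pi\int_0^\pi N_\chi(e^{i\theta}F_{d,x})\,d\theta\Big\|_{9/8}\le C_\chi .\tag{5.3}$$
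In particular, $\mathbb EX_d(x)\le C_\chi$.

Fix $x\ne y$. By Skorokhod's theorem, realize (5.1) as almost sure convergence. Proposition 4.1 gives
$$\int_0^\pi\big|N_{\chi,\mathcal T}(e^{i\theta}F_{d,x})-N_{\chi,\mathcal T}(e^{i\theta}G^x)\big|\,d\theta\to0\quad\text{almost surely},$$
and likewise at $y$. By (5.3) and Fatou's lemma these integrals are bounded in $L^{9/8}$, so their expectations also tend to zero.

Now multiply all the fields by one independent uniform phase $e^{i\theta}$. This changes the law of neither pair in (5.1). We obtain copies of $(X_d(x),X_d(y))$ that converge in $L^1$ to a pair of independent variables distributed as $X(x)$ and $X(y)$. Consequently, for every $h>0$,
$$\mathbb EX_d(x)\to I_A(x),\qquad \mathbb E(X_d(x)-h)^+\to\mathbb E(X(x)-h)^+,$$
$$\operatorname{Cov}\big(\min(X_d(x),h),\ \min(X_d(y),h)\big)\to0 .$$

By dominated convergence in $(x,y)$, the variance of $\int\zeta\min(X_d,h)\,dx$ tends to zero. The truncation error has expectation at most
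$$\int|\zeta|\,\mathbb E(X_d-h)^+\,dx\ \longrightarrow\ \int|\zeta|\,\mathbb E(X-h)^+\,dx,$$
and this limit tends to zero as $h\to\infty$. Hence
$$\int\zeta X_d\,dx\to\int\zeta I_A\,dx\quad\text{in }L^1.\tag{5.4}$$

By the definition of $X_d$,
$$\int\zeta X_d\,dx=\frac1{k^2}\sum_{\gamma\in\mathcal H(F),\ \operatorname{type}\gamma\in\mathcal T}\psi(k\operatorname{diam}\gamma)\int\zeta(\operatorname{ctr}\gamma-u/k)\,\eta(u)\,du .$$
Replacing the inner integral by $\zeta(\operatorname{ctr}\gamma)$ costs $o(1)$ in $L^1$, by uniform continuity and Theorem A. Removing the factor $\psi$ costs at most $CA^{-1/8}\sup|\zeta|+o(1)$, by (3.8).

Theorem A and (5.4), applied with $0\le\zeta\le1$, show that $\int I_A\le C$ uniformly in $A$. So $I$ is integrable. Letting $A\to\infty$ now proves Theorem B for compactly supported $\zeta$. The case of bounded continuous $\zeta$ follows from (3.8) and the integrability of $I$.

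Finally, Theorem A shows that almost surely every limit cycle is hyperbolic and of finite type. Taking $\zeta=1$ and all trees gives
$$\frac{N_d}{k^2}\to\int_{\mathbb R^2}\frac{\nu(1/\langle x\rangle)}{\langle x\rangle^3}\,dx=2\pi\int_1^\infty\frac{\nu(1/r)}{r^2}\,dr=2\pi\int_0^1\nu(a)\,da\qquad\text{in }L^1.$$
This constant is finite because $I$ is integrable, and positive by §5.2. ∎
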